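\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Telescopic actions in dimensions five and six\\ and a question of Gromov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

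\section{Introduction}

We study the spaces obtained by dividing hyperbolic space $\HH^m$ by a lattice.
By a \emph{lattice} we always mean a discrete cocompact group of isometries; it may have torsion.
The following notion is due to Panov and Petrunin \cite{PP}.

\begin{definition}
The action of a lattice $\Gamma$ on $\HH^m$ is \emph{telescopic} if every finitely presented group occurs as $\pi_1(\HH^m/\Gamma')$ for some subgroup $\Gamma'\subset\Gamma$ of finite index.
\end{definition}

They constructed such actions for $m=3$ and $m=4$.
As far as we know, no other dimension has been reached since.
We add the next two.

\begin{theorem}\label{thm:main}
There are telescopic actions on $\HH^5$ and on $\HH^6$.
The action on $\HH^6$ can be chosen to preserve orientation.
\end{theorem}

Dimension six was singled out in \cite[Section 6]{PP}.
As noted there, the twistor construction turns such an action into $12$-dimensional symplectic Fano orbifolds with any prescribed finitely presented fundamental group.

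Telescopic actions were introduced as a step towards Gromov's question whether every compact manifold is the quotient of hyperbolic space by a lattice.
Our second theorem answers this question in the negative.
Denote by $\omega_d$ the volume of the unit $d$-sphere.

\begin{theorem}\label{thm:euler}
There are constants $m_0$ and $c>0$ with the following property.
Let $m\ge m_0$, and let $\Gamma$ be a lattice such that $M=\HH^m/\Gamma$ is a topological manifold, possibly with boundary.
\begin{enumerate}
\item If $m$ is even, then the Euler characteristic of the topological space $M$ is
\[\chi(M)=(-1)^{m/2}\cdot\frac{2\vol M}{\omega_m}\cdot(1+\theta),\qquad\text{where } |\theta|\le e^{-cm}.\]
If in addition $M$ is closed and $\Gamma$ has torsion, then $|\chi(M)|\ge e^{cm}$.
\item If $m$ is odd and $\partial M\ne\varnothing$, then $(-1)^{(m-1)/2}\chi(M)>0$.
\end{enumerate}
\end{theorem}

The quotient by a torsion-free lattice is aspherical, so we get the following.

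\begin{corollary}\label{cor:gromov}
For all large even $m$, none of the manifolds $\mathbb S^m$, $\mathbb T^m$, $\mathbb{C}\mathrm{P}^{m/2}$ is homeomorphic to the quotient of $\HH^m$ by a lattice.
The same holds for $\mathbb S^1\times\mathbb D^{m-1}$ for all large $m$.
\end{corollary}

\parbf{Remarks.}
Two cases are left open.
We do not decide whether $\HH^m$ has a telescopic action for $m\ge7$, and we have no \emph{closed} counterexample to Gromov's question in odd dimensions.

The closest predecessor of Theorem~\ref{thm:euler} is Vinberg's theorem that compact Coxeter polytopes do not exist in $\HH^m$ for $m\ge30$ \cite{V}.
Our method is different from his.
It is nearer to the work of Samet \cite{S1,S2}, who bounded the singular set of an orbifold in terms of its volume, and of Fisher and Hurtado \cite{FH}, who applied a Margulis lemma to reflection groups.
In those papers the dimension is fixed, while for us the whole point is how the constants depend on it.

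\parbf{Outline of the proof.}
In Section~\ref{sec:group} we show that one Coxeter group $T$ with five generators has the algebraic form of the telescopic property.
In Section~\ref{sec:orbifolds} we find lattices in dimensions $6$ and $5$ that map onto $T$ with kernel generated by torsion.
The first comes from a Coxeter polytope of Bugaenko, and the second acts on one of its mirrors.

Theorem~\ref{thm:euler} is proved in Section~\ref{sec:gromov}, which does not depend on these constructions.
The error in the Gauss--Bonnet formula for $M$ is bounded by the volumes of the singular strata.
A tube of fixed radius and bounded codimension around a $d$-dimensional stratum has volume at least $c\cdot e^{cd}$ times that of the stratum.
On the other hand, after a thin part is discarded, only polynomially many tubes pass through one point.
So the strata are exponentially small.

\section{Motivation}

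Here is Gromov's question, in the form discussed in \cite[Section 2]{PP}.

\begin{question}\label{q:gromov}
Given a compact smooth $m$-manifold $M$, can one find a lattice $\Gamma$ with $\HH^m/\Gamma$ PL-homeomorphic to $M$?
\end{question}

For surfaces the answer is yes.
By a theorem of Hilden, Lozano, Montesinos and Whitten \cite{HLMW}, it is also yes for closed orientable $3$-manifolds, and the finite index subgroups of a single lattice suffice.
Panov and Petrunin asked whether such a universal lattice exists in every dimension.
Corollary~\ref{cor:gromov} answers both questions in the negative, even if arbitrary homeomorphisms are allowed.

The assumption that the quotient is a manifold will be used only through the following part of a theorem of Lange \cite[Theorem A]{L}.
A \emph{rotation} is an orthogonal map whose fixed subspace has codimension two.

\begin{theorem}[Lange]\label{thm:lange}
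Let $F\subset \mathrm O(m)$ be a finite group such that $\RR^m/F$ is a topological manifold, possibly with boundary.
Then $F$ is generated by reflections, rotations, and subgroups conjugate to the binary icosahedral group in $\mathrm{SO}(4)\subset\mathrm O(m)$.
The boundary is nonempty if and only if $F$ contains a reflection.
\end{theorem}

If we keep only the fundamental group of $M$ in Question~\ref{q:gromov}, then the Euler characteristic is no longer an obstruction, and we are led to telescopic actions.
These can be described algebraically.
Let $\langle\Tor\Gamma\rangle$ be the subgroup generated by the elements of finite order in $\Gamma$.
By Armstrong's theorem \cite{Ar}, for any lattice $\Gamma$ we have
\[\pi_1(\HH^m/\Gamma)\cong\Gamma/\langle\Tor\Gamma\rangle.\]
Let us call an abstract group $\Gamma$ \emph{telescopic} if every finitely presented group is isomorphic to $\Gamma'/\langle\Tor\Gamma'\rangle$ for some $\Gamma'\subset\Gamma$ of finite index.
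Thus a lattice is telescopic exactly when its action is.

\section{Telescopic Coxeter group}\label{sec:group}

Consider the group
\[T=\langle\, a,b_1,b_2,b_3,b_4\mid a^2=b_i^2=(b_ib_j)^2=(ab_i)^8=1\,\rangle.\]

\begin{proposition}\label{prop:T}
The group $T$ is telescopic.
\end{proposition}

A group with a telescopic subgroup of finite index is clearly telescopic.
We need one more way to transfer the property.

\begin{lemma}\label{lem:transfer}
Let $\varphi\colon\Gamma\to V$ be an epimorphism whose kernel is generated by elements of finite order.
Suppose that every element of finite order in $V$ has a preimage of finite order.
If $V$ is telescopic, then so is $\Gamma$.
\end{lemma}

\begin{proof}
Given $V'\subset V$ of finite index, set $\Gamma'=\varphi^{-1}(V')$.
The subgroup $\langle\Tor\Gamma'\rangle$ contains $\ker\varphi$ and maps onto $\langle\Tor V'\rangle$.
Hence $\Gamma'/\langle\Tor\Gamma'\rangle\cong V'/\langle\Tor V'\rangle$.
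\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:T}]
Let $V$ be the right-angled Coxeter group with generators $s_0,\dots,s_4$ and $t_{ij}=t_{ji}$, $0\le i<j\le4$, where the only commutation relations say that $t_{ij}$ commutes with $s_i$ and with $s_j$.
Each element of finite order in $V$ is conjugate into one of the subgroups $\langle s_i,t_{ij}\rangle$.
We first show that $V$ is telescopic and then pass to $T$.

\parit{Step 1.}
Let $G$ be a finitely presented group.
Choose a closed connected triangulated PL $4$-manifold $N$ with $\pi_1N\cong G$.
The vertices of its barycentric subdivision are colored by $0,\dots,4$.
Let $\Omega$ be the set of $4$-simplices of this subdivision.
Let $s_i$ send each simplex to its neighbor across the face opposite to the vertex of color $i$.

An orbit of $\langle s_i,s_j\rangle$ consists of the simplices around one triangle.
They are the vertices of the dual $2$-cell, a polygon whose sides are labelled alternately by $s_i$ and $s_j$.
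In each such polygon choose a reflection in an axis through the midpoints of two opposite sides, and let $t_{ij}$ act on the vertices by this reflection.
It preserves the labels, so it commutes with $s_i$ and $s_j$.
We get a transitive action of $V$ on $\Omega$ in which no generator has a fixed point.
Let $V'$ be the stabilizer of a base point.

Consider the graph with vertex set $\Omega$ that has one edge for each generator $s$ and each pair $\{x,sx\}$.
Its fundamental group maps onto $V'$, and the kernel is normally generated by the loops $(s_it_{ij})^2$.
Every loop that uses only the labels $s_i$ and $t_{ij}$ defines a conjugacy class of elements of finite order in $V'$, and all such classes arise this way.
Therefore $V'/\langle\Tor V'\rangle$ is the fundamental group of the complex obtained as follows: for all $i\ne j$, attach a disc to each component of the subgraph with labels $s_i$ and $t_{ij}$.

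These components are squares and bigons.
Draw the edges labelled $t_{ij}$ as parallel chords of the corresponding polygon.
They cut the polygon precisely into these squares and bigons.
So our complex is the $2$-skeleton of the dual cell decomposition of $N$, and its fundamental group is $G$.

\parit{Step 2.}
The Gram matrix of $T$ has signature $(4,1)$.
Thus $T$ is the reflection group of a polyhedron in $\HH^4$ with five facets.
The facet $a$ of this polyhedron does not meet $b_i\cap b_j$, since $\langle a,b_i,b_j\rangle$ is infinite.

The $16$ images of the polyhedron under $\langle b_1,\dots,b_4\rangle$ form a Coxeter polyhedron.
Its facets correspond to the reflections $x_I=b_Iab_I$, where $I\subset\{1,2,3,4\}$ and $b_I=\prod_{i\in I}b_i$.
Call $I$ and $J$ \emph{neighbors} if one is obtained from the other by adding an element.
The facets $x_I$ and $x_J$ meet only if $I$ and $J$ are neighbors, and then the angle is $\pi/4$.

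Double this polyhedron across the facet $x_\varnothing$.
We get a Coxeter group $U$ of index $32$ in $T$, generated by the involutions $x_I$ and $y_I=ax_Ia$ with $I\ne\varnothing$.
Its remaining defining relations are
\[(x_Ix_J)^4=(y_Iy_J)^4=1\ \text{ for neighbors } I,J,\qquad (x_{\{i\}}y_{\{i\}})^2=1.\]
Call two generators \emph{adjacent} if they appear together in one of these relations.
Define $\varphi\colon U\to V$ by
\begin{align*}
x_{\{i\}}&\mapsto s_i, & x_{\{i,j\}}&\mapsto t_{ij}, & x_I&\mapsto1\ \text{ if }|I|\ge3,\\
y_{\{i\}}&\mapsto t_{0i}, & y_I&\mapsto s_0\ \text{ if }|I|\ge2.
\end{align*}
Adjacent generators go to commuting elements, so $\varphi$ is well defined.

Let us kill the following elements of $U$, all of finite order:
the $x_I$ with $|I|\ge3$;
the products $y_Iy_J$ for neighbors with $|I|,|J|\ge2$;
and the squares of all products of two adjacent generators.
Any two sets with at least two elements are joined by a chain of neighboring sets of this kind, so we obtain the presentation of $V$.
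Hence $\ker\varphi$ is generated by elements of finite order.
Further, each of $s_i$, $t_{ij}$, $s_it_{ij}$ is the image of a generator or of a product of two adjacent generators.
By Lemma~\ref{lem:transfer}, the group $U$ is telescopic, and therefore so is $T$.
\end{proof}

\section{Telescopic orbifolds}\label{sec:orbifolds}

Here we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:T}.

\parbf{Bugaenko's polytope.}
Bugaenko \cite{Bu} proved that the reflection group of the form
\[-(1+\sqrt2)\,x_0^2+x_1^2+\dots+x_6^2\]
over $\ZZ[\sqrt2]$ has a compact fundamental polytope $P\subset\HH^6$.
Denote this group by $W$.
The polytope has $34$ facets, and its Coxeter diagram is tabulated by Allcock in \cite[Section 2]{Al}.
We rewrite that table so as to show its symmetry.

Let $i,j$ range over $1,2,3,4$;
let $p,q$ range over the pairs $12$, $13$, $14$, $23$, $24$, $34$;
and let $\alpha,\beta$ range over the partitions $12|34$, $13|24$, $14|23$.
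With the indices taken in these orders, we rename Allcock's facets as follows.
\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$a_\alpha$: & 9, 19, 25 & $d_p$: & 17, 13, 1, 12, 3, 5\\
$b_i$: & 7, 8, 11, 14 & $e_\alpha$: & 18, 10, 4\\
$c_{\alpha,i}$: & 24, 22, 15, 6;\ \ 32, 30, 27, 16; & $f_p$: & 21, 28, 26, 31, 20, 2\\
& 34, 33, 29, 23
\end{tabular}
\end{center}
A pair of distinct facets has \emph{label} $l$ if they meet at the angle $\pi/l$.
The labels are listed below; all other pairs of facets are disjoint.
\begin{description}
\item[Label 8:] $a_\alpha b_i$;\quad $b_id_p$ ($i\in p$).
\item[Label 4:] $a_\alpha c_{\alpha,i}$;\quad $a_\alpha d_p$ ($p\in\alpha$);\quad $c_{\alpha,i}d_p$ ($i\in p\in\alpha$);\quad $d_pd_q$ ($p\cap q=\varnothing$);\quad $e_\alpha e_\beta$.
\item[Label 3:] $d_pe_\alpha$ ($p\notin\alpha$);\quad $d_pf_q$ ($|p\cap q|=1$).
\item[Label 2:] $a_\alpha d_p$ ($p\notin\alpha$);\quad $a_\alpha e_\beta$ ($\alpha\ne\beta$);\quad $a_\alpha f_p$ ($p\in\alpha$);\quad $b_ib_j$;\quad $b_ic_{\alpha,j}$ ($i\ne j$);\quad $b_id_p$ and $b_if_p$ ($i\notin p$);\quad $b_ie_\alpha$;\quad $c_{\alpha,i}d_p$ ($i\in p\notin\alpha$);\quad $c_{\alpha,i}e_\beta$ ($\alpha\ne\beta$);\quad $c_{\alpha,i}f_p$ ($i\in p\in\alpha$);\quad $d_pd_q$ ($|p\cap q|=1$);\quad $d_pe_\alpha$ ($p\in\alpha$);\quad $d_pf_p$;\quad $e_\alpha f_p$ ($p\notin\alpha$).
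\end{description}
We use the same letter for a facet and for the reflection in it.
The symmetric group $S_4$ acts on this diagram.
By Mostow rigidity it acts on $P$ by isometries, so $W\rtimes S_4$ is a lattice.

Set $a=a_{12|34}$ and $e=e_{13|24}$.
The reflections $a,b_1,\dots,b_4$ generate a copy of $T$, and $e$ commutes with it.

\subsection*{The 6-orbifold}

All the labels at $a,b_1,\dots,b_4$ are even.
Therefore killing the other $29$ generators defines a retraction $\varphi\colon W\to T$.
Let $K$ be its kernel and let $W^+$ be the orientation preserving subgroup of $W$.
Set $K_0=\langle\Tor(K\cap W^+)\rangle$; this is a normal subgroup of $W$.

If two of the killed facets meet, then the product of the two reflections lies in $K_0$.
The facets $e_\alpha$ meet each other, and every facet meets one of them.
Hence all the killed generators have the same image in $W/K_0$ as $e$.
This image is central, since $e$ commutes with $T$.
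It follows that $K/K_0$ has order two, that is, $K_0=K\cap W^+$.

For any $t\in T$, one of the elements $t$ and $te$ lies in $W^+$, and it has finite order if $t$ does.
Applying Lemma~\ref{lem:transfer} to $\varphi\colon W^+\to T$, we see that $W^+$ is telescopic.\qed

\subsection*{The 5-orbifold}

Let $H\cong\HH^5$ be the hyperplane containing the facet $e$.
Its stabilizer in $W\rtimes S_4$ induces a lattice $\Lambda$ on $H$.
The reflections of $W$ whose mirrors are orthogonal to $H$ generate a normal subgroup $R$ of $\Lambda$.
Let $D\subset H$ be the chamber of $R$ that contains the facet $e$; the facets of $D$ will be called \emph{walls}.
Then $\Lambda=R\rtimes A$, where $A$ is the stabilizer of $D$.

\parbf{The tree of tiles.}
We describe $A$ following the geometric proof of Brink's theorem on centralizers of reflections; see \cite{Br,Al2}.

The hyperplane $H$ is tiled by facets of the polytopes $wP$, $w\in W$.
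Each tile is a copy of a unique facet of $P$, called its \emph{type}.
Consider the face $x\cap y$ of a tile of type $x$.
If the label of $xy$ is even, then this face lies in a mirror of $R$.
If the label is $3$, then it does not, and the tile on its other side has type $y$.
Thus $D$ is a union of tiles of types $d_p$, $e_\alpha$, $f_p$ glued along the faces with label $3$.

In a finite reflection group of rank $3$, each mirror is orthogonal to some other mirror.
Hence no cell of codimension at least $2$ in $H$ meets the interior of $D$.
Since $D$ is convex, the adjacency graph of its tiles is a tree.

There is a natural homomorphism $\Lambda\to S_4$, and $\Lambda$ acts on types through it.
If $\sigma\in S_4$ sends the type of one tile to the type of another, then exactly one element of $\Lambda$ over $\sigma$ sends the first tile to the second.
This element lies in $A$ if both tiles lie in $D$.
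Now $S_4$ is transitive on each of the two kinds of pairs with label $3$.
So a fundamental domain for $A$ on the tree is a path of three tiles
\[t_e=e,\quad t_d,\quad t_f\qquad\text{of types}\quad e_{13|24},\quad d_{12},\quad f_{13}.\]
Their stabilizers $A_e$, $A_d$, $A_f$ are identified with the stabilizers of the types in $S_4$; in particular, $A_d=\langle(12),(34)\rangle$.
The two edge groups are $\langle(12)(34)\rangle$ and the trivial group.
Therefore
\[A=\bigl(A_e*_{\langle(12)(34)\rangle}A_d\bigr)*A_f.\]
Killing $A_f$ and $(12)\in A_d$ gives a retraction $\psi\colon A\to A_e\subset S_4$.
Its kernel $A'$ has finite index and is generated by elements of finite order.
We will show that the lattice $\Gamma=R\rtimes A'$ is telescopic.

\parbf{Coloring the walls.}
A face $x\cap b_i$ of a tile of type $x$ will be called a \emph{$b$-face} if $xb_i$ has label $2$.
The $b$-faces of $t_e$ come from $b_1,\dots,b_4$, those of $t_d$ from $b_3,b_4$, and those of $t_f$ from $b_2,b_4$.
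In $t_e$ and $t_d$ give the face coming from $b_i$ the color $i$.
Give both $b$-faces of $t_f$ the color $4$.

Each of the groups $A_e$, $A_d$, $A_f$ acts on the colors in its tile through $\psi$.
So the coloring extends to all the $b$-faces of tiles in $D$, with $A$ acting on colors through $\psi$.

Suppose that a wall contains a $b$-face $x\cap b_i$ and continues across $x\cap b_i\cap y$.
Then $x\cap y$ is not in a wall, so $xy$ has label $3$.
As $\langle x,y,b_i\rangle$ is finite, $yb_i$ has label $2$ rather than $8$.
The wall therefore continues as the $b$-face $y\cap b_i$ of the next tile.
These two $b$-faces have the same color: this holds for the pairs of tiles $t_e,t_d$ and $t_d,t_f$, and so for all adjacent pairs.

Thus each wall containing a $b$-face has a color, and $A'$ preserves it.
In particular, the four walls through the faces $e\cap b_i$ of $t_e$ lie in distinct $A'$-orbits.
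The wall through $e\cap a$ contains no $b$-face, so it lies in a fifth orbit.

\parbf{The retraction.}
Call the walls in these five orbits \emph{special}.
Send the reflections in them to $b_1,\dots,b_4,a\in T$ respectively, and send the reflections in all other walls to $1$.
Let us check the Coxeter relations of $R$.

Suppose that a special wall meets another wall at the angle $\pi/l$.
The stabilizer in $W$ of a generic point of their intersection is conjugate to the group generated by a set $J$ of three facets of $P$.
It has type $A_3$, $B_3$ or $A_1\times I_2(n)$ with $n\in\{2,3,4,8\}$.
The reflection in a special wall is conjugate in $W$ to some $a_\alpha$ or $b_i$.
These generators have only even labels, so none of them is conjugate to another generator of $W$.

If $l$ were odd, it would equal $3$.
In the groups just listed, two reflections whose product has order $3$ are conjugate to generators that carry a label $3$.
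Hence $l$ is even.
This settles all cases except the one where the two walls are sent to $a$ and to some $b_j$.
In that case $J$ consists of some $a_\alpha$, some $b_i$, and a generator conjugate to $e$.
So the stabilizer has type $A_1\times I_2(8)$, the mirror of the first factor is $H$, and $l=8$, as required.

We have obtained an $A'$-invariant homomorphism $R\to T$.
Extending it trivially on $A'$, we get a retraction $\Gamma\to T$.
Modulo $A'$ and the reflections in nonspecial walls, $\Gamma$ is generated by $T$.
So these elements normally generate the kernel of the retraction, and the kernel is generated by elements of finite order.
By Lemma~\ref{lem:transfer}, $\Gamma$ is telescopic.
Theorem~\ref{thm:main} is proved.\qed

\section{Gromov's question}\label{sec:gromov}

We regard the isometries of $\HH^m$ as linear maps of $\RR^{m,1}$.
The \emph{rank} of an isometry $g$ is the rank of $g-1$.
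Fix a positive integer $k$; for Theorem~\ref{thm:euler} we need $k=4$.
The letters $c$ and $C$ stand for positive constants that depend only on $k$ and may change from line to line.

Let $\Gamma$ be a lattice.
An element of $\Gamma$ of finite order and of rank at most $k$ will be called a \emph{turn}; the identity is included.
In this section we assume that \emph{the stabilizer of every point of $\HH^m$ is generated by turns.}

A \emph{stratum} is the fixed set of a finite subgroup of $\Gamma$, and a \emph{vertex} is a stratum of dimension $0$.
The strata form a locally finite family with finitely many $\Gamma$-orbits.
The pointwise stabilizer $F_Z$ of a stratum $Z$ is the stabilizer of a generic point of $Z$, so it is generated by turns.
The setwise stabilizer induces a lattice $\Gamma_Z$ on $Z$.
Note that the fixed set in $Z$ of an elliptic element of $\Gamma_Z$ is again a stratum.

For $d=\dim Z$ put
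\[v(Z)=2\vol(Z/\Gamma_Z)/\omega_d;\]
for a vertex this means $v(Z)=1$.
By the Gauss--Bonnet formula, the orbifold Euler characteristic $\chi_{\mathrm{orb}}(Z/\Gamma_Z)$ equals $(-1)^{d/2}v(Z)$ for even $d$ and vanishes for odd $d$.

\begin{proposition}\label{prop:strata}
Let $\mathcal F$ consist of a $\Gamma$-invariant set of strata of dimension $n\ge m-1$ together with all the strata contained in them.
Let $v_d$ be the sum of $v(Z)$ over the $\Gamma$-orbits of $d$-dimensional strata in $\mathcal F$.
If $m$ is large enough in terms of $k$, then
\[\sum_{d<n,\ d\ne1}v_d\le e^{-cm}\cdot v_n.\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:euler} modulo Proposition~\ref{prop:strata}]
By Theorem~\ref{thm:lange}, our assumption on the stabilizers holds with $k=4$.
Let $n_Z$ be the number of elements of $\Gamma$ whose fixed set is exactly $Z$.
Then
\begin{equation}\label{eq:euler}
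\chi(M)=\sum_{Z\bmod\Gamma}\frac{n_Z}{|F_Z|}\cdot\chi_{\mathrm{orb}}(Z/\Gamma_Z).
\end{equation}
Indeed, take a $\Gamma$-invariant triangulation in which each simplex $\sigma$ is fixed pointwise by its stabilizer $F_\sigma$.
We have $1=\sum_{Z\supset\sigma}n_Z/|F_\sigma|$.
To get \eqref{eq:euler}, multiply by $(-1)^{\dim\sigma}$, sum over the orbits of simplices, and group the pairs $(\sigma,Z)$ according to the orbit of $Z$.
Note that $0\le n_Z\le|F_Z|$.

Let $m$ be even.
Apply the proposition to the family of all strata.
The term $Z=\HH^m$ in \eqref{eq:euler} is $(-1)^{m/2}v_m$, and the rest is at most $e^{-cm}v_m$ in absolute value.
This gives the formula for $\chi(M)$.

Suppose in addition that $M$ is closed and $\Gamma$ has torsion.
By Theorem~\ref{thm:lange}, the point stabilizers preserve orientation, so there is a stratum of even dimension less than $m$.
Let $Z$ be a stratum of the least even dimension.
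If $Z$ is not a vertex, then the orientation preserving subgroup of $\Gamma_Z$ acts freely on $Z$, and the Euler characteristic of the quotient manifold is a nonzero integer.
In either case $v(Z)\ge\frac12$.
Hence $v_m\ge\frac12e^{cm}$, and the bound on $|\chi(M)|$ follows after decreasing $c$.

Now let $m$ be odd and $\partial M\ne\varnothing$.
Let $\mathcal F$ consist of the mirrors of reflections and the strata in them, so $n=m-1$ and $v_n>0$.
A stratum $Z$ contributes to \eqref{eq:euler} only if it has even dimension and is the fixed set of an element of $\Gamma$.
This element reverses orientation.
By Theorem~\ref{thm:lange}, $F_Z$ then contains a reflection, so $Z\in\mathcal F$.
The mirrors contribute $\frac12(-1)^{n/2}v_n$, and the rest is at most $e^{-cm}v_n$ in absolute value.
\end{proof}

It remains to prove Proposition~\ref{prop:strata}.

\subsection*{Small elements}

A point $x\in\HH^m$ defines the Euclidean norm $\sqrt{\langle u,u\rangle+2\langle u,x\rangle^2}$ on $\RR^{m,1}$.
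Let $\|\cdot\|_x$ be the corresponding operator norm.
We call $|g|_x=\|g-1\|_x$ the \emph{size} of $g$ at $x$.
We have
\[\|g\|_x=e^{\dist(x,gx)},\qquad |g|_y\le e^{2\dist(x,y)}|g|_x,\qquad |hgh^{-1}|_x=|g|_{h^{-1}x}.\]
The size is at least the maximum of $|\lambda-1|$ over the eigenvalues $\lambda$ of $g$, with equality if $gx=x$.

A cocompact lattice has no parabolic elements.
We write $\Min g$ for the fixed set of $g$ if $g$ is elliptic, and for its axis otherwise.
Set
\[\delta_0=\tfrac1{10},\qquad \delta_1=\tfrac14e^{-2}\delta_0.\]
The next lemma holds for every lattice.
Its first part is the classical argument of Zassenhaus and Frobenius; we recall it because $\delta_0$ must not depend on $m$.

\begin{lemma}\label{lem:commute}
The elements of size less than $\delta_0$ at $x$ commute with each other.
Those of rank at most $2k$ have at most $m^C$ different sets $\Min g$.
\end{lemma}

\begin{proof}
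If $g$ and $h$ have size less than $\delta_0$, then
\[|[g,h]|_x\le2\|g^{-1}\|_x\|h^{-1}\|_x|g|_x|h|_x\le\tfrac14|h|_x.\]
By discreteness all long commutators in $g$ and $h$ are trivial, so $\langle g,h\rangle$ is nilpotent.
Hence it fixes a point or preserves a geodesic.
The eigenvalues of $g$ and $h$ are within $\delta_0$ of $1$.
Thus $g$ and $h$ lie in a conjugate of $\mathrm O(m)$ or of $\RR\times\mathrm O(m-1)$, and their orthogonal parts $g_0$ and $h_0$ are within $\delta_0$ of the identity.

Frobenius' lemma says that if an orthogonal map $g_0$ commutes with $[g_0,u]$, where $u$ is orthogonal and $\|u-1\|<\sqrt2$, then $g_0$ commutes with $u$.
The sequence $h_{i+1}=[g_0,h_i]$ stays within $\delta_0$ of $1$ and reaches $1$.
Going backwards along it, we get $h_1=1$.

Our elements are diagonalizable over $\mathbb C$, so $\mathbb C^{m+1}$ is a sum of at most $m+1$ joint eigenspaces.
If $g$ has rank at most $2k$, then the image of $g-1$ is a sum of at most $2k$ of them.
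For elliptic $g$ this image determines $\Min g$.
Finally, commuting nonelliptic elements have the same axis.
\end{proof}

A point $z$ of a stratum $Z$ will be called \emph{$\delta$-thick in $Z$} if every element of $\Gamma$ of rank at most $2k$ and size less than $\delta$ at $z$ belongs to $F_Z$.
To show that there are many such points we push away from the thin part, an idea that goes back to Kazhdan and Margulis \cite{KM}.

\begin{lemma}\label{lem:thick}
For each $d\ge2$ there is $\delta$ with $m^{-C}\le\delta\le4\delta_1$ such that, in every $d$-dimensional stratum $Z$, the $\delta$-thick points fill at least half of the volume of $Z/\Gamma_Z$.
If $d\ge C\log m$, then one can take $\delta=4\delta_1$.
\end{lemma}

\begin{proof}
Let $X_\delta$ be the set of pairs $(L,z)$ such that $z\in Z$ and $L=\Min g$ for some $g\in\Gamma\setminus F_Z$ of rank at most $2k$ with $|g|_z<\delta$.
Since $d\ge2$, such an $L$ does not contain $Z$.
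Let $\nu_\delta(z)$ be the number of pairs in $X_\delta$ over $z$.

Either the points of $Z$ nearest to $L$ form a proper totally geodesic subspace of $Z$, or $Z$ and $L$ are disjoint and have exactly one common ideal point.
Let $\Phi_L$ move each point of $Z$ a distance $t$ straight away from this subspace or ideal point.
The map $\Phi_L$ is defined almost everywhere and is injective.
Its Jacobian is a product of $d-1$ factors of the form
\[\frac{\cosh(r+t)}{\cosh r},\qquad\frac{\sinh(r+t)}{\sinh r}\qquad\text{or}\qquad e^t,\]
and each of them is at least $\cosh t$.

Put $\delta=e^{-2t}\delta_0$.
Then $(L,z)\mapsto(L,\Phi_L(z))$ is an injection of almost all of $X_\delta$ into $X_{\delta_0}$, and it commutes with the stabilizer of $Z$ in $\Gamma$.
Divide by a torsion-free subgroup of finite index in this stabilizer and compare volumes.
Together with Lemma~\ref{lem:commute}, this gives
\[(\cosh t)^{d-1}\cdot\operatorname{mean}\nu_\delta\le\operatorname{mean}\nu_{\delta_0}\le m^C.\]
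Points with $\nu_\delta=0$ are $\delta$-thick.
It remains to take $t=1$ if $d\ge C\log m$, and $t=C\log m$ otherwise.
\end{proof}

\subsection*{Counting turns}

The next proof uses the polynomial method for sets with few distances; compare \cite{Ko}.

\begin{lemma}\label{lem:count}
There is $\eps=\eps(k)>0$ with $e^{2\eps}\le2$ and the following property.
Let $S$ be a set of turns that move $x$ by at most $\eps$.
Let $B\subset\HH^m$ be a totally geodesic subspace preserved by $S$.
Suppose that $B$ is fixed pointwise by all the elements of $\Gamma$ of rank at most $2k$ and size less than $\delta_1$ at $x$.
Then the elements of $S$ have at most $m^C$ different restrictions to $B$.
\end{lemma}

\begin{proof}
Let $\rho,\sigma\in S$ and $g=\rho^{-1}\sigma$.
Write $g=ur$, where $r$ fixes $x$ and $u$ is a translation of length at most $2\eps$ along a geodesic through $x$.
The rank of $r$ is at most $2k+2$.
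By the pigeonhole principle, $|r^q|_x<\delta_1/2$ for some $1\le q\le Q$, where $Q$ depends only on $k$.
For small $\eps$ we also have
\[\|g^q-r^q\|_x\le e^{2Q\eps}-1<\delta_1/2.\]
The rank of $g^q$ is at most $2k$, so $g^q$ is the identity on the linear span $E$ of $B$.

Thus $g|_E$ has order at most $Q$, and at most $2k$ of its eigenvalues differ from $1$.
Consequently, either $g|_E=1$, or $\tr(g|_E-1)$ belongs to a finite set $\Sigma$ of nonzero numbers that depends only on $k$.
The polynomial
\[X\mapsto\prod_{s\in\Sigma}\bigl(\tr(\rho^{-1}X-1)-s\bigr)\]
on $\operatorname{End}E$ vanishes at all the restrictions except $\rho|_E$, and it does not vanish at $\rho|_E$.
So distinct restrictions give linearly independent polynomials.
They have degree at most $|\Sigma|$ in at most $(m+1)^2$ variables, and the bound follows.
\end{proof}

From now on $\eps$ is fixed.
As a first application we get a Margulis lemma for turns with a polynomial constant.

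\begin{lemma}\label{lem:margulis}
There is $\eta$ with $m^{-C}\le\eta\le\delta_0/10$ such that the vertices in any ball of radius $5\eta$ lie on one geodesic and belong to at most two $\Gamma$-orbits.
\end{lemma}

\begin{proof}
Let $x$ be the center of the ball.
Let $S(r)$ be the set of turns that move $x$ by at most $r$.
We claim that, for a suitable $\eta$, the group $\Delta=\langle S(10\eta)\rangle$ fixes a point or preserves a geodesic.

Let $G(\delta)$ be the finite set of elements of rank at most $2k$ and size less than $\delta$ at $x$.
Suppose that $G(\delta_0/2)$ contains a nonelliptic element $g$.
For $\rho\in S(\eps)$, the element $\rho g\rho^{-1}$ commutes with $g$ by Lemma~\ref{lem:commute}.
So $\rho$ preserves the axis of $g$, and the claim holds whenever $10\eta\le\eps$.

Otherwise $G(\delta_0/2)$ consists of commuting elliptic elements, and they have a common fixed point.
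Put $\theta=\min\{\eps,\frac1{m+1}\}$.
The nonempty subspaces
\[B_i=\Fix G(e^{2\theta i}\delta_1),\qquad i=0,\dots,m+1,\]
decrease, so $B_i=B_{i+1}=:B$ for some $i$.
Conjugation by an element of $S(\theta)$ multiplies sizes by at most $e^{2\theta}$.
Therefore $S(\theta)$ preserves $B$.
By Lemma~\ref{lem:count}, it has at most $N$ restrictions to $B$, where $N\le m^C$ is an integer independent of $x$.

Put $r=\theta/(2N+1)$ and let $R_j$ be the set of restrictions to $B$ of the elements of $S((2j+1)r)$.
The nonempty sets $R_0\subset\dots\subset R_N$ have at most $N$ elements, so $R_j=R_{j+1}$ for some $j$.
Then $R_j$ is invariant under conjugation by $R_0$.
Thus $\langle R_0\rangle$ is generated by a finite conjugation-invariant set of elements of finite order.
By Dietzmann's lemma any such group is finite, so it fixes a point of $B$.
The claim follows for $10\eta=\min\{r,\delta_0\}$.

For each vertex $p$ in the ball, $\Delta$ contains $F_p$, and $p$ is the only fixed point of $F_p$.
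If $\Delta$ fixes a point, there is thus at most one such vertex.
If $\Delta$ preserves a geodesic, then $p$ lies on it, and some element of $F_p$ reverses it.
A discrete group of isometries of a line has at most two orbits of centers of reflections.
\end{proof}

\subsection*{Comparing strata}

A maximal stratum properly contained in a stratum $Y$ will be called a \emph{side} of $Y$.
If $Z$ is a side of $Y$, then $F_Z\setminus F_Y$ contains a turn $\rho_Z$, and by maximality
\begin{equation}\label{eq:side}
Z=Y\cap\Fix\rho_Z.
\end{equation}
In particular, $Z$ has codimension at most $k$ in $Y$.

\begin{lemma}\label{lem:sides}
Let $Y$ be a stratum and $d\ge2$.
The sum of $v(Z)$ over the $\Gamma_Y$-orbits of $d$-dimensional sides of $Y$ is at most $m^{Cm}\cdot v(Y)$.
If $d\ge C\log m$, then it is at most $m^Ce^{-cd}\cdot v(Y)$.
\end{lemma}

\begin{proof}
Put $j=\dim Y-d\le k$.
Since $\omega_{d+j}\le C\omega_d$, it is enough to prove the same bounds for volumes.

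Let $N_Z$ be the order of the pointwise stabilizer of $Z$ in $\Gamma_Y$.
Suppose that for each $Z$ in a $\Gamma_Y$-invariant family of sides we choose, equivariantly, a \emph{tube} $U_Z\subset Y$.
By this we mean the union of the normal discs of some radius $r_Z$ over a $\Gamma_Z$-invariant set that fills at least half of $Z/\Gamma_Z$.
If no point lies in more than $\mu$ tubes, then integrating the number of tubes over $Y/\Gamma_Y$ gives
\begin{equation}\label{eq:tubes}
\sum_{Z\bmod\Gamma_Y}\frac{\tau(r_Z)}{2N_Z}\cdot\vol(Z/\Gamma_Z)\le\mu\cdot\vol(Y/\Gamma_Y),
\end{equation}
where
\[\tau(r)=\omega_{j-1}\int_0^r(\cosh s)^d(\sinh s)^{j-1}\,ds.\]
We apply this to two families, separated by a large constant $N_0=N_0(k)$.

\parit{Sides with $N_Z>N_0$.}
The pointwise stabilizer of $Z$ in $\Gamma_Y$ is a subgroup of $\mathrm O(j)$.
By Jordan's theorem it has a subgroup of index at most $C$ contained in a torus of dimension at most $j/2$.
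By the pigeonhole principle it contains an element $g_Z\ne1$ of size at most $CN_Z^{-2/j}$ at the points of $Z$; here sizes are measured in $Y$.
Since $Z$ is a side, $\Min g_Z=Z$.

Define $r_Z$ by $CN_Z^{-2/j}e^{2r_Z}=\delta_0/2$, and let $U_Z$ be the whole $r_Z$-neighborhood of $Z$ in $Y$.
For large $N_0$ we have $r_Z\ge2$.
Integrating over $[r_Z-1,r_Z]$, we get
\[\tau(r_Z)\ge c(\cosh1)^{d-1}e^{jr_Z}\ge ce^{cd}N_Z.\]
On $U_Z$ the size of $g_Z$ is less than $\delta_0$.
Lemma~\ref{lem:commute}, applied to $\Gamma_Y$, gives $\mu\le m^C$.
So \eqref{eq:tubes} yields the stronger of the two bounds for this family.

\parit{Sides with $N_Z\le N_0$.}
Take $\delta$ from Lemma~\ref{lem:thick}, and let $U_Z$ be the tube of radius $\eps/4$ over the $\delta$-thick points of $Z$.
Since $\tau(\eps/4)\ge ce^{cd}$, it is enough to show that $\mu\le m^{Cm}$, and that $\mu\le m^C$ if $\delta=4\delta_1$.

Let $\mathcal Z$ be the set of sides whose tubes contain a given point.
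The projections of this point to the sides $Z\in\mathcal Z$ are $\delta$-thick and lie within $\eps/2$ of each other.
Let $x$ be one of them.
Then each $\rho_Z$ with $Z\in\mathcal Z$ moves $x$ by at most $\eps$, and we have the following.
\begin{itemize}
\item[$(*)$] An element of $\Gamma$ of rank at most $2k$ and size less than $\delta/2$ at $x$ fixes every $Z\in\mathcal Z$ pointwise. In particular, it fixes $x$.
\end{itemize}

If $\|\rho_Z-\rho_{Z'}\|_x<\delta/4$, then $(*)$ applies to $\rho_Z^{-1}\rho_{Z'}$.
In this case $\rho_Z$ and $\rho_{Z'}$ agree on $Z\cup Z'$, and $Z=Z'$ by \eqref{eq:side}.
So the matrices $\rho_Z-1$ are $\delta/4$-separated.
They have rank at most $k$ and norm at most $3$, so each is a sum of $k$ tensor products of two vectors of length at most $3$.
Approximating these vectors by the points of a net, we get
\[|\mathcal Z|\le(C/\delta)^{2k(m+1)}\le m^{Cm}.\]

Now let $\delta=4\delta_1$.
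Let $G$ be the set of elements of rank at most $2k$ and size less than $\delta_1$ at $x$, and put $B=\Fix G$.
By $(*)$, $B$ contains every $Z\in\mathcal Z$.
If $g\in G$, then $\rho_Zg\rho_Z^{-1}$ has size less than $\delta/2$, so it fixes $x$, as does $g$.
The size of an element fixing $x$ is determined by its eigenvalues; hence $\rho_Zg\rho_Z^{-1}\in G$.
It follows that all the $\rho_Z$ preserve $B$.
By Lemma~\ref{lem:count}, they have at most $m^C$ restrictions to $B$.
Since $Z=Y\cap\Fix(\rho_Z|_B)$, we get $|\mathcal Z|\le m^C$.
\end{proof}

Lemma~\ref{lem:thick} does not apply to vertices, so they need a separate argument.
Say that a vertex $p$ is \emph{attached} to a stratum $Y$ if $Y$ is minimal among the strata of dimension at least $2$ that contain $p$.
In this case $\dim Y\le k+1$.

\begin{lemma}\label{lem:vertices}
The vertices attached to $Y$ belong to at most $m^C\cdot v(Y)$ orbits of $\Gamma$.
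\end{lemma}

\begin{proof}
We work with the lattice $\Gamma_Y$ and measure sizes in $Y$.
Take $\eta$ from Lemma~\ref{lem:margulis}.
Call $y\in Y$ \emph{good} if $|g|_y\ge\eta$ for all nontrivial $g\in\Gamma_Y$.
The elements that move a good point by at most $1$ form a bounded $c\eta$-separated set of matrices with at most $k+2$ rows.
So there are at most $m^C$ of them.
Hence the $\eta$-ball around a good point projects to a set of volume at least $m^{-C}$ in $Y/\Gamma_Y$.

To each attached vertex $p$ we assign a good point $y_p$.
If $p$ is good, we put $y_p=p$.
Otherwise choose $g\ne1$ with $|g|_p<\eta$, and set $L_p=\Min g$.

We claim that $p\in L_p$ and $\dim L_p\le1$.
If $gp=p$, this holds because $p$ is attached to $Y$.
If $gp\ne p$, then the vertices $p$, $gp$, $g^2p$ lie on one geodesic by Lemma~\ref{lem:margulis}.
So $g$ preserves this geodesic.
Having no eigenvalue $-1$, it translates along it.

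Let $\Lambda_p$ be the stabilizer of $L_p$ in $\Gamma_Y$.
It has the following property.
\begin{itemize}
\item[$(**)$] If a nontrivial $h\in\Lambda_p$ has size less than $\delta_0$ somewhere, then $\Min h=L_p$.
\end{itemize}
Indeed, $h$ has no eigenvalue $-1$, so it translates along $L_p$ or fixes it pointwise.
In the latter case $\Fix h$ contains $L_p$ and has dimension at most $1$.
This finishes the argument if $L_p$ is a geodesic.
If $L_p$ is a point, note that $\Fix g$ and $\Fix h$ both have even codimension, so they coincide.

Consider a ray in $Y$ that starts at $p$ and is orthogonal to $L_p$.
An element of $\Lambda_p$ that has size less than $\delta_0$ at some point of the ray moves $p$ by less than $\delta_0$.
So there are finitely many such elements.
By $(**)$, the size of each nontrivial one tends to infinity along the ray.
Therefore the ray contains a point $y_p$ at which the least size of a nontrivial element of $\Lambda_p$ equals $\eta$; let $h_p$ attain it.
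Any element of $\Gamma_Y$ of smaller size at $y_p$ commutes with $h_p$, so it lies in $\Lambda_p$ and is trivial.
Thus $y_p$ is good.

Suppose that neither $p$ nor $q$ is good and $\dist(y_p,\gamma y_q)\le2\eta$ for some $\gamma\in\Gamma_Y$.
Then $\gamma h_q\gamma^{-1}$ commutes with $h_p$, and $\gamma L_q=L_p$ by $(**)$.
Projecting to $L_p$, we get $\dist(p,\gamma q)\le2\eta$.

Choose one attached vertex $p$ from each $\Gamma$-orbit that has one, and project the $\eta$-balls around the points $y_p$ to $Y/\Gamma_Y$.
By Lemma~\ref{lem:margulis}, each point is covered at most twice by the balls of good vertices and at most twice by the others.
Comparing volumes finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strata}]
Each stratum in $\mathcal F$ of dimension less than $n$ is a side of a stratum in $\mathcal F$.
Each vertex in $\mathcal F$ is attached to a stratum in $\mathcal F$.
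Put $v_d=0$ for $d>n$.
For large $m$, Lemmas~\ref{lem:sides} and~\ref{lem:vertices} give
\[v_0\le m^C\max\{v_2,\dots,v_{k+1}\},\qquad v_d\le\lambda_d\max\{v_{d+1},\dots,v_{d+k}\}\quad(2\le d<n),\]
where
\[\lambda_d=\begin{cases}e^{-cm}&\text{if } d\ge m/2,\\ 1&\text{if } C\log m\le d<m/2,\\ m^{Cm}&\text{if } d<C\log m.\end{cases}\]
By downward induction,
\[v_d\le e^{-cm(n-d)/k}\cdot v_n\qquad\text{for } m/2\le d<n.\]
Hence $v_d\le e^{-cm^2}v_n$ for $C\log m\le d<m/2$, with a new constant $c$.
There remain at most $C\log m$ steps, and together they lose a factor of at most $e^{Cm(\log m)^2}$.
This is negligible against $e^{-cm^2}$, and the proposition follows by summing over $d$.
\end{proof}

\section{Comments}

\parbf{Coxeter polytopes.}
A compact Coxeter polytope has a vertex, so $v_0\ge1$ for its reflection group.
For large $m$, Proposition~\ref{prop:strata} and formula \eqref{eq:euler} would then make its Euler characteristic exponentially large, whereas it equals $1$.
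So we recover the absence of such polytopes in high dimensions.
We have not tried to estimate $m_0$, and our argument would not come close to Vinberg's bound.

\parbf{Other singularities.}
The formula for $\chi(M)$ in even dimensions used only that the point stabilizers are generated by elements of bounded rank.
It therefore holds for every $k$, with $m_0$ and $c$ depending on $k$, whether or not the quotient is a manifold.

\parbf{Dimensions seven and higher.}
By Proposition~\ref{prop:T}, a lattice is telescopic as soon as it retracts onto $T$ with kernel generated by torsion.
We do not know such a lattice for $m\ge7$.
Our examples come from a form over $\mathbb Q(\sqrt2)$, so they also leave open whether the lattices over $\mathbb Q(\sqrt5)$ proposed in \cite[Section 6]{PP} are telescopic for $m\ge5$.
In the other direction, Theorem~\ref{thm:euler} does not exclude simply connected quotients with large Euler characteristic.

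\end{document}
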